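\documentclass{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\prf}{\noindent{\bf Proof:}\ }
\newcommand{\finprf}{\hfill\rule{5pt}{5pt}\medskip}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\MM}{\mathbb M}
\newcommand{\D}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\ft}{\mathfrak t}
\newcommand{\vt}{\vartheta}
\newcommand{\ev}{\mathrm{even}}
\newcommand{\od}{\mathrm{odd}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

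\title{The first conformal Steklov eigenvalue of the M\"obius band,\\ double-row monodromy and symmetry breaking}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the Steklov problem on the M\"obius band, we find the sharp upper bound for the first normalized eigenvalue in {\em every} conformal class, together with all maximizing metrics. For bands at least as wide as the critical M\"obius band of Fraser and Schoen, the maximizer is rotationally symmetric. For every thinner band the symmetry is broken: the bound is the logarithmic derivative of a theta function, and the maximizing boundary density is an elliptic function. The proof treats the free boundary condition for harmonic maps into a ball as an integrable boundary condition. A {\em Moutard transformation} shows that the holomorphic curve attached to a maximizer lies on a quadric. This provides a {\em boundary matrix} and a {\em double-row monodromy matrix}, whose spectrum forces the maximizer to be invariant under a half turn. An explicit family of test maps then identifies it.
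\end{abstract}

\section{Introduction}
The study of sharp bounds for Steklov eigenvalues goes back to Weinstock \cite{W}, who proved that $\sigma_1L\le2\pi$ on a simply connected surface, where $\sigma_1$ is the first positive eigenvalue and $L$ is the length of the boundary. Fraser and Schoen \cite{FS} related the problem to free boundary minimal surfaces and found the maximum of $\sigma_1L$ over all metrics on the annulus and on the M\"obius band. On the latter it equals $2\pi\sqrt3$ and is attained by the critical M\"obius band. We refer to \cite{CGGS} for a survey.

A finer problem is to maximize $\sigma_1L$ within a given conformal class. The supremum is called the first {\em conformal Steklov eigenvalue}, and the maximizers correspond to free boundary harmonic maps into a ball. Petrides \cite{P} showed that a smooth maximizer exists when the supremum exceeds $2\pi$, and this inequality was established for all annuli and M\"obius bands in \cite{MP}, see also \cite{P2}. The supremum tends to $2\pi$ when the class degenerates \cite{Med}. Rotationally symmetric metrics are well understood \cite{FS,FSa}, but they cannot be the whole answer. For the annulus, Karpukhin and M\'etras \cite{KM} showed that they do not maximize in thin classes, and predicted a loss of symmetry as soon as the modulus drops below the critical one. For M\"obius bands thinner than the critical one, neither the value nor a maximizer has, to our knowledge, been determined in any class.

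In this paper, we solve the problem for all M\"obius bands. Each conformal class is represented by exactly one flat band
\[
\MM_T=\{z=x+iy:\ |y|\le T\}/(z\sim\bar z+\pi)\,,\qquad T>0\,,
\]
whose boundary is the circle $y=T$, $x\in\RR/2\pi\ZZ$. A conformal metric enters the Steklov problem only through its boundary length element $\rho(x)\,dx$. Let $\Lambda(T)$ be the supremum of $\sigma_1L$ over smooth densities $\rho>0$, and let $T_*$ be the critical modulus, $\tanh T_*=1/\sqrt3$. For $T\ge T_*$ it is elementary that $\Lambda(T)=2\pi\coth T$. To describe the answer for $T<T_*$, consider the theta function
\begin{equation}\label{theta}
\vt(t)=\sinh t\prod_{l\ge1}\frac{1-2q^l\cosh2t+q^{2l}}{(1-q^l)^2}\,,\qquad q=e^{-2H}\,.
\end{equation}
We show that there is exactly one pair $(H,\alpha)$ such that
\begin{equation}\label{system}
\vt'(\alpha)=0\,,\qquad\vt(\alpha+T)+\vt(\alpha-T)=0\,,\qquad0<\alpha<H\,,\quad T<H\,,
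\end{equation}
that $\Lambda(T)=2\pi\,\vt'(T)/\vt(T)$, and that the only maximizer, up to scaling and translation, is
\begin{equation}\label{rho}
\rho_T(x)=\frac{\vt'(T)}{\vt(T)}+4\sum_{l\ge1}\frac{\sinh2lT}{\sinh2lH}\cos2lx\,.
\end{equation}

The main difficulty is to prove that a maximizer has any symmetry at all. We obtain it from the {\it double-row monodromy matrix} of Sklyanin \cite{S1,S2}. His boundary matrices have been applied to free boundary surfaces of constant mean curvature in \cite{KS}, and related integrable methods to overdetermined problems on ring domains in \cite{CFM}. What we use is a positivity property of the monodromy, which bounds the number of its exceptional spectral values.

The paper is organized as follows. In Section~\ref{sec2}, we attach a holomorphic curve to a maximizer, show that it lies on a quadric, and derive a boundary zero curvature condition. In Section~\ref{sec3}, we study the double-row monodromy matrix and deduce that the density has period $\pi$. In Section~\ref{sec4}, we construct a family of test maps and solve the extremal problem among densities of period $\pi$. The main result, Theorem~\ref{main}, is proved in Section~\ref{sec5} and illustrated there by two examples. Section~\ref{sec6} contains concluding remarks.

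\section{Eigenmaps, Moutard transformations and boundary zero curvature conditions}\label{sec2}
We first recall how maximizers give rise to harmonic maps. We then show that these maps satisfy a quadratic constraint, which leads to a $2\times2$ boundary matrix.

\subsection{The Steklov problem and eigenmaps}
The Dirichlet-to-Neumann operator of $\MM_T$ is
\[
\D e^{inx}=d_ne^{inx}\,,\qquad d_n=n\tanh nT\quad(n\text{ even})\,,\qquad d_n=n\coth nT\quad(n\text{ odd})\,.
\]
The Steklov problem reads $\D\phi=\sigma\rho\phi$, and $L=\int\rho$. Integrals without further indication are over $\RR/2\pi\ZZ$. The Dirichlet integral of the harmonic extension of $\phi$ is $E(\phi)=\int\bar\phi\,\D\phi$. Thus $\sigma_1(\rho)=1$ if and only if $\D-\rho$ has exactly one negative eigenvalue and a nonzero kernel. The function $\Lambda$ is continuous, since $d_n(T)/d_n(\tilde T)$ lies between $T/\tilde T$ and $\tilde T/T$. We use three known facts.
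\begin{enumerate}
\item[(F1)] If $\Lambda(T)>2\pi$, it is attained by a smooth positive density \cite[Theorem 2]{P}.
\item[(F2)] On a M\"obius band, $\sigma_1$ has multiplicity at most $4$ \cite[Corollary 1.4.1]{KKP}.
\item[(F3)] $\Lambda(T)\to2\pi$ as $T\to0$ \cite[Theorem 1.4 and the remark following it]{Med}.
\end{enumerate}

Let $\cH$ be the algebra of holomorphic functions on the strip $|y|\le T$, smooth up to the boundary, such that $f(\bar z+\pi)=\overline{f(z)}$. They have period $2\pi$ and real mean. By Fourier expansion, every smooth harmonic function on $\MM_T$ is the real part of a unique $f\in\cH$. If $f=u+iv$ on the line $y=T$, then $\D u=-v'$.

\begin{definition}
Let $\sigma_1(\rho)=1$. An {\bf eigenmap} for $\rho$ is a map $u:\RR/2\pi\ZZ\to\RR^4$ with $|u|=1$ and $\D u=\rho u$.
\end{definition}
Let $f\in\cH^4$ be the curve attached to an eigenmap, and let the dot denote the complex bilinear product. On $y=T$ we have $v'=-\rho u$, that is, $f'=u'-i\rho u$. Hence $f'\cdot f'$ is real on the boundary of the strip, so it is a real constant:
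\begin{equation}\label{hopf}
f'\cdot f'=|u'|^2-\rho^2=c\,.
\end{equation}
Moreover $u'=f'-(u\cdot f')u$. Solving this as a holomorphic differential equation for $u$, we extend $u$, and hence the boundary value $\bar f=2u-f$, holomorphically to the inner side of the line $y=T$. By reflection, $f$ is holomorphic across that line.

The next lemma is a one-sided version of \cite[Proposition 5.2]{FS}.
\begin{lemma}\label{lagrange}
Let $\varepsilon>0$ and $\sigma_1(\rho)=1$ on $\MM_T$. Suppose that $(\rho,T)$ maximizes $\sigma_1L-\varepsilon\tilde T$ among all densities on the bands $\MM_{\tilde T}$ with $\tilde T\le T$ close to $T$. Then $\rho$ has an eigenmap with $c>0$.
\end{lemma}
\prf
We have $\partial_Td_n=n^2-d_n^2$. So for a first eigenfunction $\phi$, the derivative of $E(\phi)$ in $T$ is $\dot E(\phi)=\int(\phi'^2-\rho^2\phi^2)$. Normalize by $\int\rho\phi^2=L$. The pairs $(\phi^2,\dot E(\phi))$ have a compact, finite-dimensional convex hull. If it contains $(1,s)$ with $s\ge\varepsilon$, then by (F2) we get an eigenmap with $2\pi c=s$. Otherwise it is strictly separated from this ray: there are a smooth function $h$ and $\tau\ge0$ such that $\int h\phi^2+\tau\dot E(\phi)<\int h+\tau\varepsilon$ for all $\phi$. Along the path $(\rho+sh,T-s\tau)$, the right derivative at $s=0$ of the maximized quantity is
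\[
\min_\phi\Big(-\tau\dot E(\phi)-\int h\phi^2\Big)+\int h+\tau\varepsilon>0\,,
\]
a contradiction.
\finprf

\subsection{Moutard transformations and the quadratic constraint}
The following is a boundary version of the classical transformation of Moutard \cite{Mou}. The function $\rho$ need not be positive here.
\begin{lemma}\label{moutard}
Let $g\in\cH$ have no zero in the closed strip. Write $g=g_1+ig_2$ on $y=T$ and suppose that $g_1'=\rho g_2$. Put $\tilde\rho=\rho+2(\arg g)'$. Then the kernels of $\D-\rho$ and $\D-\tilde\rho$ have the same dimension.
\end{lemma}
\prf
Let $\varphi=\varphi_1+i\varphi_2\in\cH$ satisfy $\varphi_2'=-\rho\varphi_1$. On $y=T$ we find $\re(g\varphi'-\varphi g')=(g_1\varphi_1+g_2\varphi_2)'$. The mean of $g\varphi'-\varphi g'\in\cH$ is real, so it vanishes. Hence there is a unique $\tilde\varphi\in\cH$ with
\[
(g\tilde\varphi)'=g\varphi'-\varphi g'\,,\qquad\re(g\tilde\varphi)=\re(\bar g\varphi)\quad\text{on }y=T\,.
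\]
Write $g'/g=\ell+i\chi$ on $y=T$. Since $\tilde\varphi'=\varphi'-(g'/g)(\varphi+\tilde\varphi)$, we have
\[
\im\tilde\varphi'+\tilde\rho\re\tilde\varphi=(\rho+\chi)\re(\tilde\varphi-\varphi)-\ell\im(\tilde\varphi+\varphi)\,.
\]
The hypothesis on $g$ says that $(\rho+\chi,\ell)$ is proportional to $(g_1,g_2)$. So the right-hand side is a multiple of $\re(g\tilde\varphi-\bar g\varphi)=0$, and $\re\tilde\varphi$ lies in the kernel of $\D-\tilde\rho$. If $\tilde\varphi=0$, then $\varphi$ is a real multiple of $g$ with $\re(\bar g\varphi)=0$, so $\varphi=0$. Finally, $1/g$ satisfies the hypothesis for $\tilde\rho$ and leads back to $\rho$. This gives an injection in each direction.
\finprf

\begin{proposition}\label{quadric}
For an eigenmap with $L>2\pi$, the function $f\cdot f$ is a real constant $R$. Thus, on $y=T$, we have $u\cdot v=0$ and $|v|=r$ with $r>0$ and $R=1-r^2$.
\end{proposition}
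\prf
On $y=T$, the function $h=f\cdot f\in\cH$ has real part $h_1=1-|v|^2$ and imaginary part $h_2=2u\cdot v$. Therefore $h_1'=\rho h_2$. Suppose that $h$ is not constant. It takes real values, as $h_2$ has mean zero. Let $C_0$ be the least real value of $h$ on the closed strip. For $C<C_0$, apply Lemma~\ref{moutard} with $g=h-C$. We obtain a continuous family $\rho_C$ which tends to $\rho$ as $C\to-\infty$. Hence $\int\rho_C=L$. The kernel of $\D-\rho_C$ has constant dimension, so $\D-\rho_C$ has exactly one negative eigenvalue for all $C<C_0$.

Since $h$ is an open map, it takes the value $C_0$ only on the boundary. Let $z_j=x_j+iT$ be the finitely many such points on $y=T$, and write $h-C_0=b(z-z_j)^m+\cdots$. The relation $h_1'=\rho h_2$ gives $\re b=0$. Unless $m=1$ and $\im b>0$, the function $h$ takes real values below $C_0$ inside the strip. So, as $C\uparrow C_0$, a simple zero of $h-C$ approaches $z_j$ from above. It follows that
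\[
\rho_C\,dx\ \rightharpoonup\ \rho_\infty\,dx+2\pi\sum_j\delta_{x_j}\,,\qquad\rho_\infty\text{ bounded}.
\]
Take a logarithmic cut-off $0\le\phi\le1$ with $\phi(x_1)=1$, with small support and with small $E(\phi)$. In the basis $(\phi,1-\phi)$, the limit of the quadratic form of $\D-\rho_C$ is as close as we please to $\operatorname{diag}(-2\pi,\,2\pi-L)$. This gives two negative eigenvalues for $C$ near $C_0$, a contradiction. So $h$ is constant. We have $r>0$ because $v'\ne0$.
\finprf

\subsection{The boundary matrix}
From now until the end of Section~\ref{sec3}, we fix an eigenmap with $L>2\pi$ and $c>0$. Identify $\CC^4$ with the $2\times2$ matrices in such a way that $\RR^4$ becomes the real quaternions. Let $a^\sharp$ be the adjugate of $a$, and let $\bar a$ be the complex conjugate of the vector $a$. Then
\[
\det a=a\cdot a\,,\qquad a^\sharp b+b^\sharp a=2\,a\cdot b\,,\qquad\bar a^\sharp=a^\dagger\,.
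\]
The matrix $\xi=f^\sharp f'$ is traceless, with $\det\xi=Rc$ and $\xi(\bar z+\pi)=-\xi(z)^\dagger$. We consider the linear problem
\begin{equation}\label{lax}
\psi'=-\lambda\,\xi(z)\,\psi
\end{equation}
on the strip. On $y=T$ we define the {\bf boundary matrix}
\[
K(x,\lambda)=1-\lambda(R+f^\dagger f)=1-2\lambda(1+iu^\sharp v)\,.
\]
It is a Darboux matrix of the kind that underlies the bicycle correspondence of curves, cf.~\cite{BLPT}. The matrix $iu^\sharp v$ is Hermitian with eigenvalues $\pm r$. So $K$ has orthogonal eigenspaces, and its eigenvalues $k_\pm=1-2\lambda(1\pm r)$ do not depend on $x$. On $y=T$,
\[
\xi+\xi^\dagger+(f^\dagger f)'=2(u^\sharp f'+\bar f'^\sharp u)=4\,u\cdot u'=0\,.
\]
Together with $f\xi=Rf'$, this gives the {\bf boundary zero curvature condition}
\begin{equation}\label{bzc}
K'=\lambda\,(\xi^\dagger K+K\xi)\,.
\end{equation}
It has two consequences. First, if $\psi$ solves \eqref{lax}, then $K\psi(x+iT)$ satisfies the same equation in $x$ as $\psi(x+\pi-iT)$. Second, for real $\lambda$ and two solutions $\psi_1,\psi_2$, the quantity $\psi_1^\dagger K\psi_2$ is constant along $y=T$.

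\section{Half-periodicity from the double-row monodromy matrix}\label{sec3}
We now show that $\rho$ has period $\pi$. The key step is a count of the values of $\lambda$ at which two commuting monodromies degenerate together.

\subsection{The double-row monodromy matrix}
On the solution space of \eqref{lax}, identified with $\CC^2$ by evaluation at $iT$, define
\[
(\cM\psi)(z)=\psi(z+2\pi)\,,\qquad(\cG\psi)(x+iT)=K(x,\lambda)^{-1}\psi(x+\pi-iT)\,.
\]
The second definition makes sense by \eqref{bzc}. These operators commute, with $\det\cM=1$ and $\det\cG=1/\det K$. The matrices $\cM$ and $\hat\cG=(\det K)\,\cG$ are entire of exponential type in $\lambda$. Crossing the strip twice and returning to the starting point gives the {\bf double-row monodromy matrix}
\[
\cT=(\det K)\,\cG^2\cM^{-1}\,,\qquad\det\cT=1\,.
\]
Put $\Delta=\tr\cM$ and $\ft=\frac12\tr\cT$. By the Cayley--Hamilton identity for $\hat\cG$,
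\begin{equation}\label{trace}
2\ft=\frac{\tr\hat\cG\ \tr(\hat\cG\cM^{-1})}{\det K}-\Delta\,.
\end{equation}
Let $I=\{\lambda\in\RR:k_+k_-\le0\}$ and $J=\RR\setminus I$. The set $I$ is a compact interval if $R>0$, a half-line if $R=0$, and two half-lines if $R<0$. It has $d$ endpoints, where $d=2$ if $R\ne0$ and $d=1$ if $R=0$. They are simple zeros of $\det K$. So $\ft$ has at most simple poles there, and no other poles.

Let $\psi$ be a common eigenvector, with $\cM\psi=e^{2\pi ik}\psi$, $\cG\psi=\zeta\psi$ and $\cT\psi=t\psi$. The function $\chi=e^{-ikz}\psi=\sum\chi_ne^{inz}$ is periodic, and
\[
\chi(x+\pi-iT)=\zeta e^{-i\pi k-2Tk}K\chi(x+iT)\,.
\]
Multiply by $\chi(x+iT)^\dagger$ and integrate. The left-hand side becomes $2\pi\sum(-1)^n|\chi_n|^2$, which is real. We have $\int\chi^\dagger K\chi=A_+k_++A_-k_-$ with $A_\pm\ge0$ not both zero. Squaring, we obtain
\begin{equation}\label{key}
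t\,e^{-4Tk}\,\frac{(A_+k_++A_-k_-)^2}{k_+k_-}\in[0,\infty)\,.
\end{equation}
For $\lambda\notin I$, the ratio $k_+/k_-$ avoids $(-\infty,0]$. The fraction in \eqref{key} is then the square of a number with positive real part, so $te^{-4Tk}\notin(-\infty,0]$. Hence there is a unique number $P$ with
\begin{equation}\label{P}
e^{2P}=t\,,\qquad|\im P-2T\im k|<\pi/2\,.
\end{equation}
The other pair of eigenvalues, $(e^{-2\pi ik},1/t)$, gives $-P$. So $F=P^2$ is a continuous function on $\CC\setminus I$. It is holomorphic, because $\cosh2P=\ft$. We also put $\eta(\lambda)=2T|\im k|$, which is continuous on $\CC$. By \eqref{P},
\begin{equation}\label{A}
\mathcal A:=\{\lambda\notin I:\ F>0\}=\{\lambda\notin I:\ \ft>1,\ \eta<\pi/2\}\,.
\end{equation}

\begin{lemma}\label{real}
a) On $J$ we have $\eta=0$, $F\ge0$ and $\ft\ge1$.\\
b) $F$ vanishes to order at least two at the $d$ points $\lambda=0$ and, if $R\neq0$, $\lambda=1/R$. They lie in $J$.\\
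c) $\ft$ takes no value in $(1,\infty)$ in the interior of $I$.
\end{lemma}
\prf
a) On $J$ the form $K$ is definite and preserved by $\cM$, so $k$ is real. Then \eqref{key} gives $t>0$, and $P$ is real.

b) At both points $\det K=1$. At $\lambda=0$ we have $\cM=\cG=1$. At $\lambda=1/R$ the solutions are the columns of $f^\sharp$, and $K=-f^\dagger f/R$, so $\cM=1$ and $\cG=-1$. Thus $F=0$ at these points, and the order is even by a).

c) Suppose that $\ft>1$. Then $\cT$ has eigenvalues $t^{\pm1}$ with $t>1$, and its eigenvectors $\psi_1,\psi_2$ are common eigenvectors. Let $\cG\psi_j=\zeta_j\psi_j$ and $\cM\psi_1=w\psi_1$, so that $t=\zeta_1/(\zeta_2w)$. As $\lambda$ is real, $\psi_1(\bar z+\pi)^\dagger\psi_2(z)$ does not depend on $z$. Evaluating at $x+iT$ and at $x+\pi-iT$ gives
\[
(\bar\zeta_1-\bar w\zeta_2)\,\psi_1^\dagger K\psi_2=0\,.
\]
Since $|t|\ne1$, we get $\psi_1^\dagger K\psi_2=0$. As $K$ is nondegenerate, $\psi_1^\dagger K\psi_1$ is a nonzero constant. Hence $k$ is real and $\int\chi^\dagger K\chi\ne0$. Since $k_+k_-<0$, the expression in \eqref{key} is negative, a contradiction.
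\finprf

\subsection{Large values of the spectral parameter}
Let $\nu=\lambda\sqrt{Rc}$ if $R\ne0$, and $\nu=\sqrt{-c\lambda}$ if $R=0$. Let $W=f''\cdot f''$. From $\xi'=c+f^\sharp f''$ and $f\cdot f''=-c$ we get
\begin{equation}\label{W}
\det\xi'=RW-c^2\,.
\end{equation}

\begin{lemma}\label{wkb}
As $\lambda\to\infty$, we have $\eta=2T|\im\nu|+O(1)$. On a ray where $\im\nu$ is unbounded, $\cM$ has for large $\lambda$ two eigenvectors $\psi_\pm$ with eigenvalues $w_\pm$, and the matrix sending $w_\pm^{1/2}\psi_\pm(x+iT)$ to $\psi_\pm(x+\pi+iT)$ is $O(|\lambda|^{1/2})$, for any choice of the square roots.
\end{lemma}
\prf
We first find a gauge $\Psi=V\psi$ on $y=T$, periodic up to sign, with $\sup\|V\|\,\sup\|V^{-1}\|=O(|\lambda|^{1/2})$, such that
\begin{equation}\label{gauge}
\Psi'=\big(\operatorname{diag}(i\nu,-i\nu)+O(1)\big)\Psi\,.
\end{equation}
If $R\ne0$, it suffices to diagonalize $\xi$. If $R=0$, then $\xi$ is nilpotent and nonzero. So $\xi\psi=[b,\psi]\,b$, where the bracket is the determinant and $b$ is periodic up to sign. We have $\det\xi'=-[b,b']^2$, so $[b,b']=\pm c$ by \eqref{W}, and $b''=Qb$ for a periodic function $Q$. Then $p=[b,\psi]$ satisfies $p'=[b',\psi]$ and $p''=(Q\pm c\lambda)p$. The sign is $+$, because $\eta=0$ as $\lambda\to-\infty$ in $J$. We take $\Psi=(p'+i\nu p,\,p'-i\nu p)$.

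Gronwall's inequality and \eqref{gauge} give $\eta\le2T|\im\nu|+O(1)$. For large $|\im\nu|$, a narrow cone around one coordinate axis is forward invariant, and a narrow cone around the other is backward invariant. Each contains an eigenvector of $\cM$, whose dominant component has logarithmic growth rate $\pm|\im\nu|+O(1)$. Both claims follow.
\finprf

In particular $\im P$ is unbounded, and neither $F$, $\ft$ nor $\Delta$ is constant.

\begin{proposition}\label{count}
If $\det K\ne0$, $\ft=1$ and $\eta=0$ at a point $\lambda_0\in\CC$, then $\lambda_0$ is one of the $d$ points of Lemma~\ref{real}\,b).
\end{proposition}
\prf
The set $\mathcal A$ is a union of analytic arcs, which we orient by increasing $\ft$. At each critical point of $\ft$ in $\mathcal A$ there are as many incoming as outgoing arcs, and we pair them off. Every arc of $\mathcal A$ that leaves a point where $\ft=1$ then continues to a maximal path. Different initial arcs give paths with no arc in common. At least $2d$ paths start at the points of Lemma~\ref{real}\,b). Any other point $\lambda_0$ as in the statement is the start of a further path, by \eqref{A} and Lemma~\ref{real}\,c). So it suffices to show that there are at most $2d$ paths.

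Along a path, $\ft$ increases to a limit in $(1,\infty]$. The limit set of the path in the Riemann sphere is connected and countable, so it is a point. By maximality this point is not in $\CC\setminus I$. By Lemma~\ref{real}\,c) it is not interior to $I$. Nor is it an endpoint of $I$ where $\ft$ is regular: there $\ft$ is real on the real axis, so it would exceed $1$ at nearby points of $I$. Thus each path ends at a pole or at $\infty$. Each of the at most $d$ simple poles receives at most one path.

It remains to show that at most $d$ paths go to $\infty$. By Lemma~\ref{wkb}, $\im\nu$ is bounded on $\mathcal A$. Taking both signs of $\nu$ into account, the far part of $\mathcal A$ therefore lies in $d$ half-strips of the form $\re\nu>C$, $|\im\nu|<C$. For large $C$, each of them lies in a half-plane $\re\nu>C$ which avoids $I$. On this half-plane $F$ is a holomorphic function of $\nu$. It has polynomial growth, because $\cosh2P=\ft$ and
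\[
|\im P|=2T|\im\nu|+O(1)\,.
\]
In the two quadrants where $\pm\im\nu$ is large, $P$ thus has a holomorphic branch with $\im(P-2T\nu)$ bounded. The derivative of $P-2T\nu$ is then $O(1/|\nu|)$ on the rays $\arg\nu=\pm\pi/4$, so $F/\nu^2\to4T^2$ on these rays. By the Phragm\'en--Lindel\"of theorems, the same holds uniformly in the sector between them. Cauchy's estimate gives $d\sqrt F/d\nu\to2T$ in the half-strip. So $\sqrt F$ is injective on its far part and tends to $\infty$ there. At most one path can go to $\infty$ in it.
\finprf

\subsection{A square root of the monodromy}
We conclude with an argument in the spirit of Borg's theorem on potentials with half the period \cite{B,Ho}.
\begin{theorem}\label{half}
If $\rho$ has an eigenmap with $L>2\pi$ and $c>0$, then $\rho(x+\pi)=\rho(x)$.
\end{theorem}
\prf
Let $\lambda_0$ be a zero of $\Delta-2$, and write $\cM-\Delta/2=(\lambda-\lambda_0)^m\,\Xi(\lambda)$ with $\Xi(\lambda_0)\ne0$. We claim that $\det\Xi(\lambda_0)\ne0$. Otherwise $\Xi(\lambda_0)$ is nilpotent, and $\hat\cG(\lambda_0)$, which commutes with it, has a double eigenvalue. There are two cases.
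\begin{itemize}
\item If $\det K(\lambda_0)\ne0$, then $\ft=1$ and $\eta=0$ at $\lambda_0$. By Proposition~\ref{count}, $\lambda_0\in J$. But on $J$ the matrix $\cM-\Delta/2=(\cM-\cM^{-1})/2$ is skew-adjoint for the definite form $K$. Hence so is $\Xi(\lambda_0)$, which cannot be nilpotent.
\item If $\det K(\lambda_0)=0$, then $\hat\cG(\lambda_0)$ is nilpotent. Both traces in the numerator of \eqref{trace} vanish at $\lambda_0$, so $\ft(\lambda_0)=-1$. This contradicts $\ft\ge1$ on $J$.
\end{itemize}
Since $\Delta^2-4=-4(\lambda-\lambda_0)^{2m}\det\Xi$, the zero of $\Delta-2$ has order $2m$. Therefore
\[
\mathcal S=\frac{\cM-1}{\sqrt{\Delta-2}}
\]
is entire, of finite order, and satisfies $\mathcal S^2=\cM$. Define $B(x,\lambda)$ by $\psi(x+\pi+iT)=B(x,\lambda)(\mathcal S\psi)(x+iT)$. It is entire of finite order in $\lambda$. By Lemma~\ref{wkb} it is $O(|\lambda|^{1/2})$ on all but at most two rays. By the Phragm\'en--Lindel\"of and Liouville theorems, it does not depend on $\lambda$. Differentiating its definition gives $B'=0$ and
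\[
\xi(z+\pi)=B\,\xi(z)\,B^{-1}\,.
\]
If $R\ne0$, then $W$ has period $\pi$ by \eqref{W}. If $R=0$, then $\xi''=f'^\sharp f''+f^\sharp f'''$ gives $\det\xi''=-cW\pm2\det(f,f',f'',f''')$, with a sign fixed by the orientation of $\RR^4$. Applying the argument also to a mirror image of $u$, we see again that $W$ has period $\pi$. Finally, on $y=T$, equation \eqref{hopf} gives
\[
\im W=-2u''\cdot(\rho u)'=2c\rho'\,.
\]
So $\rho'$ has period $\pi$, and hence so has $\rho$.
\finprf

\section{Test maps and densities of period $\pi$}\label{sec4}
We construct a path of maps into the unit sphere of $\CC\times\RR$ that joins a constant map to $(e^{2ix},0)$. For $T<T_*$, its point of highest energy is an eigenmap for $\rho_T$. The maps are Fourier series of elliptic functions of the second kind. Elliptic pole ans\"atze for a related spin equation appear in \cite{BKL}.

\subsection{Theta function identities}
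Let $T>0$, $a=2\alpha>0$ and $H>\max(T,\alpha)$. Put $a_n=a$ for even $n$ and $a_n=0$ for odd $n$, and
\[
s_n=\sinh(Hn-a_n)\,,\qquad C_n=\coth(Hn-a_n)-\sgn(n-\tfrac12)\,.
\]
We need the four sums
\begin{gather*}
\Phi=\sum_{n}C_n\sinh2nT-\coth T\,,\qquad S=\sum_{\ev}C_n\cosh2nT-1\,,\\
\beta=\sum_{\ev}C_n-1\,,\qquad\delta=2\sum_{\ev}nC_n-2\sum_{\od}nC_n-1\,.
\end{gather*}
By \eqref{theta}, we have $\vt(t+H)=-e^{2t+H}\vt(t)$, and $\log\vt$ is strictly concave on $(0,H)$. Its derivative is
\begin{equation}\label{Z}
Z(t)=\frac{\vt'(t)}{\vt(t)}=\coth t-4\sum_{n\ge1}\frac{\sinh2nt}{e^{2nH}-1}\,.
\end{equation}

\begin{lemma}\label{thetalemma}
$\Phi$ is a negative multiple of $\vt(\alpha+T)+\vt(\alpha-T)$. If $\Phi=0$, then $S+\beta=-Z(\alpha)$ and $\delta=S^2-\beta^2$.
\end{lemma}
\prf
Let $\vt_2(t)=\vt(t+i\pi/2)/\vt(i\pi/2)$, which is even and positive for real $t$. Put $\Pi=\vt\vt_2$ and $Z_2=\vt_2'/\vt_2$. Consider
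\[
A(t)=\sum_{\ev}C_ne^{2nt}-1-\coth2t\,,\qquad O(t)=\sum_{\od}C_ne^{2nt}-\frac1{\sinh2t}\,.
\]
For $-H<t<0$ we have $A(t)=2\sum_{l\in\ZZ}e^{4lt}/(1-e^{2a-4Hl})$. We use Kronecker's formula \cite{We},
\[
\sum_{l\in\ZZ}\frac{x^l}{1-yp^l}=\frac{(p;p)_\infty^2\,(xy;p)_\infty(p/xy;p)_\infty}{(x;p)_\infty(p/x;p)_\infty(y;p)_\infty(p/y;p)_\infty}\,,\qquad|p|<|x|<1\,.
\]
It gives the first of the identities
\[
A(t)=-\frac{\Pi(\alpha+t)}{2\Pi(t)\Pi(\alpha)}\,,\qquad O(t)-O(\alpha)=-\frac{\vt(\alpha-t)\,\vt_2(\alpha+t)}{2\Pi(t)\Pi(\alpha)}\,.
\]
For the second, note that $O=(Z_2-Z)/2$ by \eqref{Z}. Both sides are elliptic with periods $H$ and $i\pi$, have the same two simple poles and residues, and vanish at $t=\alpha$.

At $t=T$, the odd part of $A(t)+O(t)-O(\alpha)$ is $\Phi$ and its even part is $S-O(\alpha)$. By the two identities, both are multiples of $\vt(\alpha+T)+\vt(\alpha-T)$. For $\Phi$ the factor is $-(\vt_2(\alpha+T)+\vt_2(\alpha-T))/(4\Pi(T)\Pi(\alpha))<0$. So $\Phi=0$ implies $S=O(\alpha)$. The constant term of $A$ at $t=0$ is $\beta=-(Z(\alpha)+Z_2(\alpha))/2$, whence $S+\beta=-Z(\alpha)$. The identities also give $A(t)A(-t)=O(\alpha)^2-O(t)^2$. The coefficient of $t$ in $A-O$ is $\delta$, so the constant term of this relation reads $\beta^2+\delta=O(\alpha)^2$.
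\finprf

Explicitly,
\begin{equation}\label{Phi}
\Phi=\sum_{n\ne0}\frac{2\sinh2|n|T}{e^{2|Hn-a_n|}-1}-\coth T\,.
\end{equation}
This is a function of $(a,H)$ with positive definite Hessian. It increases with $T$. As $H$ grows from $\max(T,\alpha)$ to $\infty$, it decreases from $+\infty$ to $-\coth T$. So the equation $\Phi=0$ defines an analytic function $H(a)$ on $(0,\infty)$, with $H''>0$. From now on $H=H(a)$, and we put
\begin{equation}\label{mu}
\mu(a)=Z(\alpha)=2-2\sum_{\ev}C_n\cosh^2nT\,.
\end{equation}
The system \eqref{system} is equivalent to $H=H(a)$, $\mu(a)=0$.

\subsection{The family of maps}
Define a complex function $X$ and a real even function $Y$ by
\[
X=\sum_{\ev}X_ne^{inx}\,,\quad X_n=\frac{\cosh nT}{s_n}\,,\qquad Y=\sum_{\od}Y_ne^{inx}\,,\quad Y_n=\frac{\sinh nT}{s_n}\,.
\]
Let $\D_\mu$ act on even modes by the multiplier $(n-\mu)\tanh nT$. Let $\rho$ be given by the right-hand side of \eqref{rho} with $H=H(a)$.

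\begin{proposition}\label{family}
The function $|X|^2+Y^2$ is a constant $N$. Moreover $\D_\mu X=\rho X$ and $\D Y=\rho Y$.
\end{proposition}
\prf
We split $1/(s_ms_n)$ into a difference of two hyperbolic cotangents. For even $j>0$ this gives
\[
\sinh(Hj)\sum_n\frac{B(n)}{s_ns_{n+j}}=\sum_nC_n\big(B(n)-B(n-j)\big)-2\sum_{-j<n\le0}B(n)\,.
\]
Take $B(n)=\frac12\big(\cosh(2n+j)T+(-1)^n\cosh jT\big)$, so that the sum on the left is the $j$-th Fourier coefficient of $|X|^2+Y^2$. Then $B(n)-B(n-j)=\sinh jT\sinh2nT$, and the finite sum equals $\frac12\sinh jT\coth T$. The right-hand side is $\Phi\sinh jT=0$. This proves the first claim.

Now let $j$ be odd, and let $n$ run over the odd integers with $m=n+j$. For a function $B$ of $p=m+n$,
\begin{align*}
\Sigma[B]&:=\sinh(Hj-a)\sum_n\frac{B(m+n)}{s_ms_n}\\
&\phantom{:}=\sum_{\od}C_nB(2n+j)-\sum_{\ev}C_mB(2m-j)+\sum_{\od}\big(\sgn n-\sgn(n+j-\tfrac12)\big)B(2n+j)\,.
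\end{align*}
The last sum is finite. It equals $1-j$ for $B=1$ and for $B=p$, and $\cosh jT-\sinh jT\coth T$ for $B=\cosh pT$. Hence, whether or not $\Phi=0$,
\begin{equation}\label{Sigma}
\Sigma[1]=-\beta-j\,,\qquad\Sigma[p]=j\beta-\delta\,,\qquad\Sigma[\cosh pT]=\Phi\sinh jT-S\cosh jT\,.
\end{equation}
Take $B=\cosh pT-\cosh jT=2\sinh mT\sinh nT$ and let $a\to0$ with $H$ fixed. Then $S-\beta\to0$ and $\Phi\to-Z(T)$, and we get
\[
2\sum_{m\ne0}\frac{\sinh mT}{\sinh mH}\,Y_{m-j}=d_jY_j-Z(T)\,Y_j\,.
\]
This is $\D Y=\rho Y$. Next, the $j$-th Fourier coefficient of $2(Y\D_\mu X-X\D Y)$ corresponds to $B=(j-\mu)\cosh pT-(p-\mu)\cosh jT$. By \eqref{Sigma} and Lemma~\ref{thetalemma},
\[
\Sigma[B]=\big(-j(S+\beta+\mu)+\mu(S-\beta)+\delta\big)\cosh jT=0\,.
\]
So the coefficient vanishes if $a\ne H(a)$, and by continuity also at the isolated values where $a=H(a)$. Therefore $Y\D_\mu X=\rho XY$, and we may divide by the analytic function $Y$.
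\finprf

Let $U_a=(X,Y)/\sqrt N$. Its energy is $E(U_a)=2\pi e(a)$, where we put
\[
e=\frac1N\Big(\sum d_nX_n^2+\sum d_nY_n^2\Big)\,,\qquad\gamma=\frac1N\sum\tanh(nT)\,X_n^2\,.
\]

\begin{proposition}\label{peak}
$U_a$ tends to $(-1,0)$ as $a\to0$ and to $(e^{2ix},0)$ as $a\to\infty$, with all derivatives. The system \eqref{system} has a solution if and only if $T<T_*$. In that case the solution $a=a_T$ is unique, depends analytically on $T$, and is the only point where $e$ attains its maximum.
\end{proposition}
\prf
Differentiation gives $\partial_a\Phi=2N\gamma$ and $\partial_H\Phi=-2Ne$. Hence $H'=\gamma/e$, which is positive because $|s_n|<|s_{-n}|$ for even $n>0$. The terms of \eqref{Phi} with odd $n$ keep $H$ away from $T$. So, as $a\to0$, only the coefficient $X_0=-1/\sinh a$ is unbounded. This gives the first limit, with $e\to0$ and $\mu\to+\infty$. As $a\to\infty$, we have $H\to\infty$ and only the terms with $n=2$ survive. This gives the second limit, with $C_2\sinh4T\to\coth T$. By \eqref{mu},
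\[
\mu(\infty)=2-\frac{\coth T}{\tanh2T}\,,
\]
which is negative exactly when $T<T_*$.

By Chebyshev's sum inequality for the increasing sequences $n$ and $\tanh nT$,
\[
N\gamma\sum nX_n^2\le\sum X_n^2\ \sum d_nX_n^2<Ne\sum X_n^2\,.
\]
So \eqref{mu} gives $\mu'=-2\big(\sum X_n^2-H'\sum nX_n^2\big)<0$. This proves the claims about \eqref{system}.

Pair the equations of Proposition~\ref{family} with $\partial_aU_a$, which is pointwise orthogonal to $U_a$. We obtain $e'=\mu\gamma'$. As $\gamma=H'e$, this reads
\[
(1-\mu H')\,e'=\mu H''e\,.
\]
For $a>a_T$ it gives $e'<0$. For $a<a_T$ it gives $e'\ne0$, and so $e'>0$ because $e(0)=0$.
\finprf

\subsection{The extremal density}
Let $T<T_*$ and $U=U_{a_T}$. Then $\D U=\rho_TU$. The squared length of the harmonic extension of $U$ is subharmonic, so $\rho_T=U\cdot\D U>0$ by Hopf's lemma. Put
\[
\Lambda_0(T)=E(U)=\int\rho_T=2\pi Z(T)\,.
\]

\begin{proposition}\label{extremal}
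We have $\sigma_1(\rho_T)=1$, $\Lambda_0(T)>2\pi$ and $\Lambda_0'(T)>0$.
\end{proposition}
\prf
The operator $\D-\rho_T$ preserves the functions with $\phi(x+\pi)=\pm\phi(x)$. We treat the two signs in turn.

Even antiperiodic functions extend to harmonic functions on $(-\frac\pi2,\frac\pi2)\times(0,T)$ that vanish on the three sides other than $y=T$. The extension $\sum_{\od}e^{inx}\sinh ny/\sinh nH$ of $Y$ is positive there, being a multiple of the Poisson kernel of $(-\frac\pi2,\frac\pi2)\times(0,H)$ with pole at $iH$. So $Y$ is the ground state of this mixed problem, and $\D-\rho_T\ge0$ on these functions. Odd antiperiodic functions lead to the same problem with the density $\rho_T(x+\frac\pi2)$. Up to an additive constant and a positive factor, $\rho_T$ is the Poisson kernel of the cylinder $\RR/\pi\ZZ\times(0,H)$ at height $T$. So it is symmetric decreasing on $(-\frac\pi2,\frac\pi2)$. Steiner symmetrization in $x$ then gives $\D-\rho_T\ge0$ on the odd functions as well.

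Functions of period $\pi$ lead to the Steklov problem on $\RR/\pi\ZZ\times(0,T)$, with a Neumann condition at $y=0$. Its first positive eigenvalue has multiplicity at most two, by the usual nodal argument. Indeed, otherwise some eigenfunction vanishes to order at least two at a point of $y=T$, where it has at least three nodal sectors of alternating signs. By Courant's theorem it has two nodal domains, so the first and third sectors are joined by a loop of constant sign. As the cylinder is planar, this loop cuts the other nodal domain off from $y=T$. The Dirichlet integral over that domain then vanishes, which is absurd.

Now $\re X$ and $\im X$ are two independent eigenfunctions with eigenvalue $1$. By the multiplicity bound, the set of $T\in(0,T_*)$ for which $1$ is the first positive eigenvalue is open as well as closed. As $T\uparrow T_*$ we have $H\to\infty$, since otherwise \eqref{system} would have a solution at $T_*$. So $\rho_T\to\sqrt3$, and the eigenvalues tend to $0,1,1,d_4/\sqrt3,\dots$, with $d_4>\sqrt3$. The set is therefore nonempty, and $\sigma_1(\rho_T)=1$ for all $T<T_*$.

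The quasi-periodicity of $\vt$ gives $Z(H/2)=1$, so $\alpha>H/2$. It also gives
\[
\vt(\alpha+H/2)+\vt(\alpha-H/2)=(1-e^{2\alpha})\,\vt(\alpha-H/2)<0\,.
\]
Since $\Phi$ increases with $T$, Lemma~\ref{thetalemma} yields $T<H/2$. Hence $Z(T)>1$.

Finally, $U$ is an eigenmap to which Proposition~\ref{quadric} applies. As $\partial_TU\perp U$, we have $\Lambda_0'=\dot E(U)=2\pi c$. The three components of its curve $f$ are series in $\cos nz$, $\sin nz$ and $i\sin nz$ with real coefficients. So $f(0)$ is real, $R\ge0$ and $r\le1$. From $U'\cdot v=-U\cdot v'=\rho_T$ we get $|U'|\ge\rho_T$, that is, $c\ge0$. Equality would force $U'=\rho_Tv$ and $v'=-\rho_TU$, so that $U$ would lie in a plane through the origin. But its three components are independent. Hence $c>0$.
\finprf

We use the family $U_a$ in a balancing argument in the manner of Hersch \cite{He}.
\begin{corollary}\label{hersch}
Let $T<T_*$ and let $\rho$ have period $\pi$. Then $\sigma_1L\le\Lambda_0(T)$, with equality only if $\rho$ is a multiple of a translate of $\rho_T$.
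\end{corollary}
\prf
Every translate of $Y$ has mean zero with respect to $\rho$. The function
\[
(a,x_0)\mapsto\frac{e^{2ix_0}}{\sqrt N}\int X(x-x_0)\rho(x)\,dx
\]
extends continuously to $[0,\infty]\times\RR/\pi\ZZ$. It equals $-Le^{2ix_0}$ at $a=0$ and is constant at $a=\infty$, so it has a zero. The components of the corresponding map $U_a(x-x_0)$ are admissible test functions. Thus $\sigma_1L\le E(U_a)\le\Lambda_0(T)$. In the case of equality, $a=a_T$ and the components are first eigenfunctions, so $\sigma_1\rho(x)=\rho_T(x-x_0)$.
\finprf

\section{The conformal eigenvalue and examples}\label{sec5}
We can now put the pieces together. As in \cite{MP}, we let the modulus vary. Here this serves to produce an eigenmap with $c>0$.

\subsection{The sharp bound}
\begin{theorem}\label{main}
The first conformal Steklov eigenvalue of the M\"obius band $\MM_T$ is given as follows.
\begin{enumerate}
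\item[a)] If $T\ge T_*$, then $\Lambda(T)=2\pi\coth T$. The maximizing densities are the constants.
\item[b)] If $T<T_*$, then \eqref{system} has a unique solution $(H,\alpha)$, and
\[
\Lambda(T)=2\pi\,\frac{\vt'(T)}{\vt(T)}=2\pi\Big(\coth T-4\sum_{n\ge1}\frac{\sinh2nT}{e^{2nH}-1}\Big)\,.
\]
The maximizing densities are the positive multiples of the translates of \eqref{rho}. None of them is rotationally symmetric.
\end{enumerate}
\end{theorem}
\prf
a) As in Weinstock's proof, choose $|p|<1$ such that $\phi=(e^{ix}-p)/(1-\bar pe^{ix})$ has mean zero with respect to $\rho$. Since $d_n<nd_1$ for $n\ge2$,
\[
\sigma_1L\le E(\phi)=2\pi(1-|p|^2)^2\sum_{n\ge1}d_n|p|^{2n-2}\le2\pi d_1\,.
\]
Equality forces $p=0$ and $\D\phi=\sigma_1\rho\phi$, so $\rho$ is constant. A constant density gives $2\pi\min(d_1,d_2)$, which equals $2\pi d_1$ for $T\ge T_*$.

b) By Proposition~\ref{extremal}, $\Lambda\ge\Lambda_0>2\pi$ on $(0,T_*)$. Fix $T_0<T_*$ and $0<\varepsilon<(\Lambda_0(T_0)-2\pi)/T_0$. By (F3), the continuous function $\Lambda(T)-\varepsilon T$ attains its maximum over $(0,T_0]$ at some $T_1$. By (F1) there is a maximizing density on $\MM_{T_1}$, which we scale so that $\sigma_1=1$. By Lemma~\ref{lagrange} it has an eigenmap with $c>0$. By Theorem~\ref{half} it has period $\pi$. Corollary~\ref{hersch} now gives
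\[
\Lambda(T_0)-\varepsilon T_0\le\Lambda(T_1)\le\Lambda_0(T_1)\le\Lambda_0(T_0)\,.
\]
Letting $\varepsilon\to0$, we obtain $\Lambda=\Lambda_0$ on $(0,T_*)$.

Let $\rho$ be any maximizer on $\MM_{T_0}$, scaled so that $\sigma_1=1$. Since $\Lambda=\Lambda_0$, Lemma~\ref{lagrange} applies to it with any $0<\varepsilon<\Lambda_0'(T_0)$. So $\rho$ has period $\pi$ by Theorem~\ref{half}, and it is a translate of $\rho_{T_0}$ by Corollary~\ref{hersch}.
\finprf

In particular, $\Lambda$ is strictly increasing on $(0,T_*]$ and strictly decreasing on $[T_*,\infty)$. This recovers the bound $\sigma_1L\le2\pi\sqrt3$ of \cite{FS}.

\subsection{Two examples}
The solution is most easily computed by fixing $H$. Then $\alpha$ is the point where $\vt$ is maximal on $(0,H)$, and $T$ is the root of $\vt(\alpha+T)+\vt(\alpha-T)$ in $(0,H)$. For $H=2$ one finds $\alpha\approx1.481$, $T\approx0.619$ and $\Lambda/2\pi\approx1.691$. The constant density gives $2\tanh2T\approx1.689$ on the same band.

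Thin bands correspond to $H\to0$. By Jacobi's imaginary transformation, $\vt(t)$ is then proportional to $e^{t^2/H}\sin(\pi t/H)$, up to exponentially small terms. To this accuracy \eqref{system} becomes
\[
\cot\frac{\pi\alpha}H=-\frac{2\alpha}\pi\,,\qquad\cot\frac{\pi T}H=\frac{2\alpha}\pi\tanh\frac{2\alpha T}H\,.
\]
So $\alpha=H/2+O(H^2)$ and $T=H/2+O(H^3)$, which gives
\[
\Lambda(T)=2\pi\big(1+T+O(T^2)\big)\,,\qquad T\to0\,.
\]
By comparison, the constant density gives $4\pi\tanh2T$, which tends to zero.

\section{Concluding remarks}\label{sec6}
We computed the first conformal Steklov eigenvalue of every M\"obius band and found its maximizers. The rotational symmetry breaks exactly at the critical modulus. Below it, the extremal harmonic map takes values in a three-dimensional ball, whereas the critical M\"obius band spans four dimensions.

Several questions remain. The fact that the eigenvalue is the first one entered Sections~\ref{sec2} and \ref{sec3} only through Proposition~\ref{quadric} and the bound (F2). It would be interesting to apply the double-row monodromy matrix without the quadratic constraint, in order to classify all free boundary harmonic M\"obius bands and to reach the higher conformal eigenvalues. The Moutard transformation and the boundary zero curvature condition rest on identities that are local along the boundary. One may therefore ask what they imply for surfaces of higher topological type, where the monodromies no longer commute.

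\end{document}
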